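\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\pa{\partial}
\def\e{\varepsilon}
\def\l{\lambda}
\def\LL{\mathcal L}
\def\GG{\mathcal G}
\def\XX{\mathcal X}
\def\NN{\mathcal N}
\def\y{\langle y\rangle}
\def\dds{\frac{\mathrm d}{\mathrm ds}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Type II blow up for the energy critical NLS]{Type II blow up from smooth data for the energy critical Schr\"odinger equation in dimensions four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct finite time type II blow up solutions of the focusing energy critical nonlinear Schr\"odinger equation in dimensions $N=4,5$. The data are radial, smooth, compactly supported and arbitrarily close in $\dot H^1$ to the ground state $W$. The solutions concentrate one copy of $W$ at the scale
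$$\l(t)\sim\kappa\frac{T-t}{|\log(T-t)|^2}\ \ (N=4),\qquad \l(t)\sim\kappa(T-t)^2\ \ (N=5),$$
and the remainder converges in $\dot H^1$ as $t\to T$. The proof uses no spectral assumption and no numerics.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

This paper concerns the focusing energy critical Schr\"odinger equation
\begin{equation}\label{nls}
\begin{cases} i\pa_tu+\Delta u+f(u)=0,\quad f(u)=|u|^{p-1}u,\quad p=\frac{N+2}{N-2},\\ u_{|t=0}=u_0,\quad (t,x)\in\RR\times\RR^N,\end{cases}
\end{equation}
in dimensions
$$N=4\quad\text{and}\quad N=5.$$
Local solutions exist for data in $\dot H^1$ \cite{CW}. They conserve the mass $\int|u|^2$, when it is finite, and the energy $\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1}$. The scaling $u\mapsto\l^{-\frac{N-2}2}u(t/\l^2,x/\l)$ preserves both the equation and the energy. The threshold for scattering is given by the stationary solution
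$$W(x)=\Big(1+\frac{|x|^2}{N(N-2)}\Big)^{-\frac{N-2}2}.$$
A solution with $\sup_t\|\nabla u(t)\|_{L^2}<\|\nabla W\|_{L^2}$ is global and scatters. This is due to Kenig and Merle \cite{KM} for radial data, and to Killip and Visan \cite{KV} ($N\ge5$) and Dodson \cite{Do} ($N=4$) in general. The radial flow at and slightly above the energy of $W$ is studied by Duyckaerts and Merle \cite{DM} and by Nakanishi and Roy \cite{NR}.

Many solutions are known to blow up from the virial identity, but that argument does not describe the singularity. In particular it does not tell whether a solution can blow up in finite time while staying bounded in $\dot H^1$. Such a blow up is said to be of \emph{type II}.

\subsection{On type II blow up for energy critical problems}

For the energy critical wave equation, type II solutions were built by Krieger, Schlag and Tataru \cite{KST} for $N=3$, by Hillairet and Rapha\"el \cite{HR} for $N=4$, and by Jendrej \cite{J1} for $N=5$. The solutions of \cite{HR} are smooth, and the method extends that of Rapha\"el and Rodnianski \cite{RR} for wave maps. For the energy critical heat equation, the speeds predicted by Filippas, Herrero and Vel\'azquez \cite{FHV} were obtained by Schweyer \cite{Sw} for $N=4$ and by del Pino, Musso and Wei \cite{dPMW} for $N=5$. Merle, Rapha\"el and Rodnianski \cite{MRR1} constructed blow up for equivariant Schr\"odinger maps. There the linearized flow is governed by a single self-adjoint operator, which factorizes. Neither property holds for \eqref{nls}.

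For \eqref{nls} in dimension $N=3$, Ortoleva and Perelman \cite{OP} obtained concentration in infinite time, and Schmid \cite{Sc} obtained finite time type II blow up with a continuum of speeds. Very recently, Kim \cite{Kim} constructed smooth radial type II solutions with quantized speeds, again for $N=3$. In high dimensions, global two-bubble solutions exist for $N\ge7$ \cite{J2} and $N=6$ \cite{JLX}. Finite time concentration of a stationary solution is also known for energy supercritical nonlinearities \cite{MRR2,Li} and for the four dimensional Zakharov system \cite{KS}.

\subsection{Statement of the result}

To our knowledge, no finite time type II blow up solution of \eqref{nls} was known in any dimension $N\ge4$, even with data only in $\dot H^1$. We show that such solutions exist for $N=4,5$, and that they arise from smooth data.

\begin{theorem}[Type II blow up in dimensions four and five]\label{main}
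Let $N\in\{4,5\}$ and $\alpha^*>0$. There is a radial $u_0\in\mathcal C^\infty_c(\RR^N)$ with $\|\nabla(u_0-W)\|_{L^2}<\alpha^*$ such that the solution of \eqref{nls} blows up at a finite time $T$ and
$$\sup_{0\le t<T}\|\nabla u(t)\|_{L^2}<\|\nabla W\|_{L^2}+\alpha^*.$$
There are $\theta^*\in\RR$, $\kappa>0$, $u^*\in H^1$ and a function $\l(t)>0$ such that
\begin{equation}\label{conv}
u(t,x)-\frac{e^{i\theta^*}}{\l(t)^{\frac{N-2}2}}W\Big(\frac x{\l(t)}\Big)\to u^*\quad\text{in }\dot H^1\text{ as }t\to T.
\end{equation}
As $t\to T$ and $x\to0$,
\begin{align}
N=4:\qquad&\l(t)\sim\kappa\,\frac{T-t}{|\log(T-t)|^2},&&u^*(x)\sim\frac{i\kappa e^{i\theta^*}}{|\log|x||},\label{law4}\\
N=5:\qquad&\l(t)\sim\kappa\,(T-t)^2,&&u^*(x)\to\frac{15\pi}8\,i\sqrt\kappa\,e^{i\theta^*}.\label{law5}
\end{align}
\end{theorem}

\noindent\emph{Comments on the result}

\emph{1. On the speeds and the regularity.} The speeds are those of the heat equation in \cite{Sw,dPMW}, and \eqref{law4} is also the speed in \cite{MRR1}. For $N=4$ the equation is cubic and the solution is $\mathcal C^\infty$ for $t<T$. For $N=5$ the function $f$ is only $\mathcal C^{2,1/3}$, and we work with solutions in $H^3$.

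\emph{2. On the set of data.} The regime has two unstable directions. One comes from a real eigenvalue of the linearized flow. The other is a rotation of the phase, as in \cite{MRR1}. For every small radial perturbation $h_0$ as in \eqref{h0}, we adjust two real parameters so that the solution blows up as above; see Proposition \ref{key}. We do not prove that these parameters are unique.

\emph{3. On the spectrum.} We need to know that the linearized flow has no radial eigenvalue embedded in its continuous spectrum. Lemma \ref{noeig} proves this by an elementary argument. For the cubic equation in $\RR^3$, a result of this type was obtained with comparison arguments by Li and Yang \cite{LY}.

\emph{4. Higher dimensions.} For $N\ge6$, the formal version of our modulation law gives $\l\sim s^{-2/(N-2)}$ in the renormalized time $s$, and then $\int\l^2\,ds$ diverges. We therefore do not expect this mechanism to give finite time blow up for $N\geq 6$. We prove nothing in that range.

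\subsection{Strategy of the proof}

We take from \cite{HR} the following scheme. One corrects the slowly decaying tail of the profile so that it can be cut off at the self similar radius. One controls the error by the linearized Hamiltonian above the energy level, which decays by scaling. One removes the unstable modes by a topological argument, as in \cite{CMM}.

\medskip\noindent{\bf step 1} The profile. Let $W+g$ and $V$ be the renormalizations of $u$ and $\pa_tu$. We work mainly with $V$, in the spirit of Kato \cite{Ka}, so that only two derivatives of $f$ are needed. To leading order $V$ lies in the kernel of the linearized operator, and it is described by one complex number $\beta$. The next term of $V$ is small at the self similar radius provided
$$\beta_s\approx-|\beta|^2-\frac{2\beta\Re\beta}{\log s}\quad(N=4),\qquad\beta_s\approx-|\beta|^2\quad(N=5).$$
The logarithmic term plays the role of the constant $c_b$ of \cite{HR}. Blow up corresponds to $\beta\approx1/s$.

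\medskip\noindent{\bf step 2} Bootstrap estimates. We estimate the rest of $V$ in $\dot H^1$. This is an $\dot H^3$ bound on the solution, and it meets two difficulties.

First, the energy identity contains localized quadratic terms of the same size as the gain from scaling. In \cite{HR} they are controlled by a coercivity property which is checked numerically. We do not look for a sign. By the argument of the RAGE theorem \cite{RS}, these terms are time derivatives up to an arbitrarily small error.

Second, $\beta$ may oscillate too fast to be used in the tail of the profile. On each dyadic shell we replace it by a parameter which is read off from $g$ on that shell, and which varies more slowly. On the outermost shell, this parameter obeys the sharp modulation law.

\subsection{Notations}

All functions are radial and complex valued, and $y$ is the renormalized radius. We put $\y=\sqrt{1+y^2}$ and
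$$d=\tfrac{N-2}2\in\{1,\tfrac32\},\qquad\text{so that}\qquad p-1=\tfrac2d,\quad W\approx\y^{-2d},\quad W^{p-2}\approx\y^{2d-4}.$$
Linear means $\RR$-linear, and $f',f''$ are real differentials. We write
$$(h,k)=\Re\int h\bar k,\qquad\|h\|=\|\nabla h\|_{L^2},\qquad[h]=|h|+y|\pa_yh|.$$
The radial Sobolev and Hardy inequalities give, for $h\in\dot H^1$,
\begin{equation}\label{hardy}
\|y^dh\|_{L^\infty}+\|h/y\|_{L^2}\lesssim\|h\|,\qquad\|mh\|\lesssim\|[m]\|_{L^\infty}\|h\|.
\end{equation}
Let $\Lambda=d+y\pa_y$. The generators of scaling and phase are indexed by $\gamma\in\CC$:
$$A_\gamma=\gamma+\frac{\Re\gamma}d\,y\pa_y,\qquad\tilde A_\gamma=A_\gamma+(p-1)\Re\gamma,\qquad Z_\gamma=A_\gamma W.$$
Thus $Z_1=\Lambda W/d$ and $Z_i=iW$. We fix smooth $\Phi_1,\Phi_2$ supported in $\{y\le1\}$ such that $\ell h=(h,\Phi_1)+i(h,\Phi_2)$ satisfies $\ell Z_\gamma=\gamma$, and we set
$$\Pi h=h-Z_{\ell h},\qquad\XX=\{h\in\dot H^1_{rad}:\ \ell h=0\}.$$
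The cut off $\chi$ is smooth, equals $1$ for $y\le1$ and vanishes for $y\ge2$, and $\chi_\rho=\chi(\cdot/\rho)$. The letter $R$ denotes a dyadic number $R\geq1$. For $s\ge s_0\gg1$ we define
\begin{equation}\label{scales}
B=\sqrt s,\qquad\varrho=\begin{cases}2/\log s&(N=4),\\0&(N=5),\end{cases}\qquad\e=\begin{cases}s^{-3/2}(\log s)^{-1/2}&(N=4),\\s^{-13/10}&(N=5).\end{cases}
\end{equation}
We will choose a large dyadic number $M$, and then $s_0$. Implicit constants depend on neither, unless indicated. The symbol $o(1)$ denotes a quantity which tends to $0$ as $s_0\to\infty$ for fixed $M$, uniformly in $s\ge s_0$ and in the data.

\section{Computation of the profile}\label{secprofile}

The linearized Hamiltonian and the generator of the linearized flow are
$$Hh=-\Delta h-f'(W)h=H_+\Re h+iH_-\Im h,\qquad\LL=-iH,$$
where $H_+=-\Delta-pW^{p-1}$ and $H_-=-\Delta-W^{p-1}$. The symmetries of \eqref{nls} give $(\Delta+f'(U))A_\gamma U=\tilde A_\gamma(\Delta U+f(U))$ for every $U$. Evaluating and differentiating at $U=W$, we get
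\begin{equation}\label{comm}
\LL Z_\gamma=0,\qquad\LL A_\gamma h=\tilde A_\gamma\LL h-if''(W)(h,Z_\gamma).
\end{equation}

We use the following result of \cite[Section 5]{DM}. There are $\nu>0$ and nonzero radial Schwartz functions $Y_\pm$ with $\LL Y_\pm=\pm\nu Y_\pm$. Moreover $(Hh,h)\gtrsim\|h\|^2$ for every radial $h$ which is $\dot H^1$-orthogonal to $Z_1,Z_i$ and satisfies $(h,HY_\pm)=0$.

Put $\psi_\pm=HY_\mp$. Then $\LL^*\psi_\pm=\pm\nu\psi_\pm$ and $(Z_\gamma,\psi_\pm)=0$. Since $\Pi$ is bounded on $\dot H^1$ and $HZ_\gamma=0$, it follows that
\begin{equation}\label{coer}
\|h\|^2\le C_0(Hh,h)+C_1\big((h,\psi_+)^2+(h,\psi_-)^2\big)\qquad\text{for all }h\in\XX.
\end{equation}

\begin{lemma}[Inversion of $\LL$]\label{inv}
Let $\sigma>0$ and $1\le\rho\le\infty$, and let $|h|\le y^{-d}\y^{\sigma+d-2}$ for $y\le\rho$. The problem $\LL k=h$, $\ell k=0$ has a unique solution $k=\GG h$ which is bounded near $0$. It satisfies
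$$[\GG h]\lesssim_\sigma\y^\sigma\quad(y\le\rho),\qquad|\pa_y\GG h|\lesssim y^{1-d}\quad(y\le1).$$
\end{lemma}

\begin{proof}
Let $\phi=\Lambda W$ for $H_+$ and $\phi=W$ for $H_-$. Let $\Gamma$ be a second solution of $H_\pm\Gamma=0$, with $y^{N-1}(\phi'\Gamma-\phi\Gamma')=1$. It is unbounded at $0$, and $[\Gamma]\lesssim1+y^{-2d}$, while $[\phi]\lesssim\y^{-2d}$. Set
$$H_\pm^{-1}h=\Gamma(y)\int_0^yh\phi\,r^{N-1}dr-\phi(y)\int_0^yh\Gamma\,r^{N-1}dr,\qquad\GG h=\Pi H^{-1}(ih).$$
The bounds follow by direct integration. Uniqueness holds because the only solutions of $\LL k=0$ which are bounded near $0$ are the $Z_\gamma$.
\end{proof}

\begin{proposition}[The first two corrections]\label{prof}
For $\gamma\in\CC$, define the smooth functions
$$T_\gamma=\GG Z_\gamma,\qquad\Sigma(\gamma)=\Pi A_\gamma T_\gamma-T_{q(\gamma)},\qquad\text{where }\ q(\gamma)=|\gamma|^2+\varrho\,\gamma\Re\gamma.$$
Let $\Theta(y)=4\log y+c_0$ if $N=4$, for a suitable constant $c_0$, and $\Theta=5\pi/8$ if $N=5$. Then for all $j\ge0$,
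\begin{equation}\label{Tas}
|(y\pa_y)^j(T_\gamma-i\bar\gamma\Theta)|\lesssim_j|\gamma|/y\qquad(y\ge1).
\end{equation}
The profile $\Sigma(\gamma)$ is a quadratic form in $\gamma$, with $\ell\Sigma(\gamma)=0$ and
\begin{equation}\label{Seq}
\LL\Sigma(\gamma)=\tilde A_\gamma Z_\gamma-if''(W)(T_\gamma,Z_\gamma)-Z_{q(\gamma)}.
\end{equation}
With $\omega(y)=\y^{-1}+\varrho\,(1+|\log(\y/B)|)$, there holds
\begin{equation}\label{Sbd}
|(y\pa_y)^j\Sigma(\gamma)|+s\,|(y\pa_y)^j\pa_s\Sigma(\gamma)|\,\mathbf 1_{y\le2B}\lesssim_j|\gamma|^2\omega(y).
\end{equation}
Finally,
\begin{gather}
\Omega:=\Big(\sum_{R\le4B}R^{2d}\omega(R)^2+s^2\sum_{R\ge B/2}R^{2d-4}\omega(R)^2\Big)^{1/2}=o(s^2\e),\label{Om}\\
\sum_{M<R\le4B}\frac{\omega(R)^2}{\Theta(R)^2}\lesssim\frac1{\log M}.\label{sumM}
\end{gather}
\end{proposition}

\begin{proof}
{\bf step 1} Asymptotics of $T_\gamma$. We have $T_\gamma=-\tau_2\Im\gamma+i\tau_1\Re\gamma/d$ up to an element of the kernel, where $H_-\tau_1=\Lambda W$ and $H_+\tau_2=W$. For large $y$,
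$$\Big(\frac{\tau_1}W\Big)'=-\frac J{y^{N-1}W^2},\qquad\Big(\frac{\tau_2}{\Lambda W}\Big)'=-\frac J{y^{N-1}(\Lambda W)^2},\qquad J(y)=\int_0^yW\Lambda W\,r^{N-1}dr.$$
Here $W=(N(N-2))^dy^{-2d}(1+O(y^{-2}))$ and $\Lambda W=-dW(1+O(y^{-2}))$. Also
$$J=-64\log y+c+O(y^{-2})\quad(N=4),\qquad J=-\tfrac{3\pi}{16}15^{5/2}+O(y^{-1})\quad(N=5).$$
These expansions can be differentiated. Integration gives $\tau_1=d\,\Theta+O(1/y)$ and $\tau_2=-\Theta+O(1/y)$, together with their derivatives. This is \eqref{Tas}.

\smallskip\noindent{\bf step 2} Bounds on $\Sigma$. The identity \eqref{Seq} follows from \eqref{comm}. By \eqref{Tas}, for $y\geq1$,
$$\Sigma(\gamma)=i\bar\gamma\Re\gamma\,\big(y\Theta'/d-\varrho\Theta\big)+O(|\gamma|^2/y).$$
The bracket vanishes if $N=5$, and it equals $\varrho(4\log(B/y)-c_0)$ if $N=4$. Moreover $\pa_s\Sigma(\gamma)=-\varrho_sT_{\gamma\Re\gamma}$ with $|\varrho_s|\lesssim\varrho^2/s$. This proves \eqref{Sbd}.

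If $N=4$ then $\Omega\lesssim\sqrt s/\log s$, and if $N=5$ then $\Omega\lesssim s^{1/4}$. This gives \eqref{Om}. In both cases $\omega(R)/\Theta(R)\lesssim1/\log R$ for $M<R\le4B$, which gives \eqref{sumM}.
\end{proof}

We will turn such pointwise bounds into norms as follows. Suppose that $|(y\pa_y)^jh|\le c_R$ where $\y\approx R$, for $j\le3$. Then
\begin{equation}\label{shell}
\|h\|^2+\|y\pa_yh\|^2\lesssim\sum_RR^{2d}c_R^2,\qquad\|\LL h\|^2\lesssim\sum_RR^{2d-4}c_R^2,
\end{equation}
where for the second bound we assume that $h=0$ for $y\le1$.

\section{The trapped regime}\label{sectrap}

\subsection{The initial data}

The functions $\Phi_1,\Phi_2,\psi_+,\psi_-$ are linearly independent. We can therefore fix $\Upsilon\in\mathcal C_c^\infty$ with $\ell\Upsilon=0$, $(\LL\Upsilon,\psi_+)=1$ and $(\LL\Upsilon,\psi_-)=0$. Let $h_0$ be any radial function such that
\begin{equation}\label{h0}
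\|h_0\|_{\dot H^1\cap\dot H^3}\le s_0^{-2},\qquad\ell h_0=0,\qquad W+h_0\in L^2.
\end{equation}
For $\alpha=(\alpha_1,\alpha_2)\in[-1,1]^2$ we take $u_0=W+g_0$, where
\begin{equation}\label{data}
g_0=\chi_{B_1}T_{\beta_0}+\alpha_2s_0^{-7/4}\Upsilon+h_0,\qquad\beta_0=\frac1{s_0}\Big(1+\frac{i\alpha_1}{(\log s_0)^{5/4}}\Big),\qquad B_1=s_0^{5/8}.
\end{equation}
The choice $h_0=(\chi_\rho-1)W$ with $\rho$ large gives $u_0\in\mathcal C_c^\infty$. The solution belongs to $\mathcal C([0,T),H^3)\cap\mathcal C^1([0,T),H^1)$, depends continuously on $\alpha$, and exists as long as its $H^3$ norm stays bounded; see Appendix \ref{appA}.

\subsection{Decomposition of the flow}

By the implicit function theorem, as long as $u$ stays $\dot H^1$-close to the orbit of $W$, there are $\mathcal C^1$ functions $\l,\theta$ with $\l(0)=1$ and $\theta(0)=0$ such that
$$u(t,x)=\frac{e^{i\theta}}{\l^d}(W+g)(s,y),\qquad\ell g=0,\qquad y=\frac{|x|}\l,\qquad s=s_0+\int_0^t\frac{dt'}{\l^2}.$$
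We define $V,\mu,\beta,\xi$ by
$$\pa_tu=\frac{e^{i\theta}}{\l^{d+2}}V(s,y),\qquad\mu=-d\,\frac{\l_s}\l+i\theta_s,\qquad\beta=\ell V,\qquad V=Z_\beta+\xi.$$
Thus $\xi\in\XX$. Let $\NN(g)=f(W+g)-f(W)-f'(W)g$ and $P=f'(W+g)-f'(W)$. The chain rule, equation \eqref{nls} and its time derivative give, respectively,
\begin{align}
\pa_sg+A_\mu g&=\xi+Z_{\beta-\mu},\label{geq}\\
\LL g&=Z_\beta+\xi-i\NN(g),\label{ell}\\
\pa_sV+\tilde A_\mu V&=\LL V+iPV.\label{Veq}
\end{align}
Since $u$ is radial, $g$ is $\mathcal C^1$ in $(s,y)$ for $y>0$, and \eqref{geq} holds pointwise there. We also define $\tilde\beta$, $a_\pm$ and the two unstable coordinates $\zeta_1,\zeta_2$ by
\begin{equation}\label{coord}
g(s,B)=i\Theta(B)\overline{\tilde\beta},\qquad a_\pm=(V,\psi_\pm),\qquad\zeta_1=s(\log s)^{5/4}\Im\tilde\beta,\qquad\zeta_2=s^{7/4}a_+.
\end{equation}

\subsection{The bootstrap bounds}

Let $\delta_0=s_0^{-1/20}$. The next lemma is proved in Appendix \ref{appA}.

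\begin{lemma}[Initial bounds]\label{init}
At $s=s_0$,
\begin{gather*}
\|g\|+\|g\|_{L^\infty}=o(\delta_0),\qquad|\beta-\beta_0|+\|\xi\|=o(\e),\qquad|\tilde\beta-\beta_0|\lesssim s_0^{-3/2},\\
s_0^{7/4}a_-=o(1),\qquad\zeta_j=\alpha_j+o(1).
\end{gather*}
\end{lemma}

\begin{definition}[Exit time]
Let $s^*(\alpha)\in(s_0,\infty]$ be the supremum of the $s_1$ such that the decomposition exists on $[s_0,s_1]$ and satisfies there
\begin{gather}
|s\beta-1|\le(\log s)^{-1/2},\label{B1}\\
\|\xi\|\le\e,\qquad\|g\|+\|g\|_{L^\infty}\le\delta_0,\label{B2}\\
|a_-|\le s^{-7/4},\label{B3}\\
|\zeta_1|\le2,\qquad|\zeta_2|\le2.\label{B4}
\end{gather}
\end{definition}

Theorem \ref{main} will be deduced from the following statement.

\begin{proposition}\label{key}
Let $s_0$ be large enough. For every $h_0$ satisfying \eqref{h0}, there is $\alpha\in[-1,1]^2$ such that $s^*(\alpha)=\infty$.
\end{proposition}

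\section{Improved bounds}\label{secimp}

Throughout this section, $s$ ranges over an interval $[s_0,s_1]$ on which \eqref{B1}--\eqref{B4} hold. We record that
\begin{equation}\label{rel}
\e B^{2-d}\lesssim\frac{\Theta(B)}{s(\log s)^{3/2}}=o(1/s).
\end{equation}

\subsection*{}
\subsection{Pointwise bounds on the radiation}

\begin{lemma}\label{point}
With $\sigma=\frac1{100}$, there holds
\begin{gather}
[g]\lesssim w:=s^{-1}\y^\sigma+\e\y^{2-d},\label{g1}\\
[g-T_\beta]\lesssim\e\y^{2-d}\qquad(y\le4B),\label{g2}\\
[g-T_\beta-\GG\xi]\le o(\e)\y^{3-d},\label{g3}\\
\|g\|_{L^\infty}+\|\nabla g\|_{L^N}=o(s^{-d/2}).\label{g4}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{ell} and Lemma \ref{inv}, $g=T_\beta+\GG\xi-\GG(i\NN(g))$. By \eqref{hardy} and \eqref{B2}, $|\xi|\lesssim\e y^{-d}$ and $|g|\lesssim\delta_0\y^{-d}$. Hence $[\GG\xi]\lesssim\e\y^{2-d}$ and
\begin{equation}\label{Nbd}
|\NN(g)|\lesssim W^{p-2}|g|^2+|g|^p\lesssim\delta_0\y^{-2}|g|.
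\end{equation}
Lemma \ref{inv} then gives $\sup([g]/w)\lesssim1+\delta_0\sup(|g|/w)$. The last supremum is finite, so \eqref{g1} follows.

For $y\le4B$ we now have $|g|\lesssim s^{-1+\sigma/2}$, and therefore
$$\y^d|\NN(g)|\lesssim s^{-2+\sigma}\y^{3d-4}+s^{-p(1-\sigma/2)}B^d\lesssim s^{-31/20}.$$
For $y\ge B$, the second bound in \eqref{Nbd} gives $y^{d-1}|\NN(g)|\lesssim y^{d-3}w\lesssim s^{-31/20}$. Since $s^{-31/20}=o(\e)$, Lemma \ref{inv} yields \eqref{g2} and \eqref{g3}.

By \eqref{g1} and the last bound of Lemma \ref{inv}, we have $|g|\lesssim s^{-1}\y^{2-d}$ and $|\pa_yg|\lesssim s^{-1}y^{1-d}$. Split space at $\rho=\sqrt{\delta_0s}\ge1$, and use \eqref{B2} for $y\ge\rho$:
\begin{align*}
\|g\|_{L^\infty}&\lesssim s^{-1}\rho^{2-d}+\delta_0\rho^{-d}\lesssim s^{-1}\rho^{2-d},\\
\|\nabla g\|_{L^N}^N&\lesssim(s^{-1}\rho^{2-d})^N+(s^{-1}\rho^{1-d})^{N-2}\delta_0^2\lesssim(s^{-1}\rho^{2-d})^N.
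\end{align*}
As $s^{-1}\rho^{2-d}=\delta_0^{1-d/2}s^{-d/2}$, this proves \eqref{g4}.
\end{proof}

In particular $|P|\lesssim W^{p-2}|g|+|g|^{p-1}\lesssim1/s$, and $|V|\lesssim s^{-1}y^{-d}$.

\subsection{First bounds on the parameters}

By \eqref{Tas}, if $M$ is large and $R>M$, the linear map $\gamma\mapsto T_\gamma(R)$ has an inverse of norm $O(1/\Theta(R))$. We define the \emph{parameter at scale $R$} by
$$T_{\beta_R(s)}(R)=g(s,R).$$

\begin{lemma}\label{par}
There holds
\begin{equation}\label{mod}
|\mu-\beta|+|\pa_s\beta-\ell\LL\xi|+|\pa_sa_\pm\mp\nu a_\pm|\lesssim s^{-2}.
\end{equation}
For $M<R\le4B$,
\begin{equation}\label{betaR}
|\beta_R|\lesssim\frac1s,\qquad|\beta_R-\beta|\lesssim\frac{\e R^{2-d}}{\Theta(R)},\qquad|\pa_s\beta_R|\lesssim\frac{\e R^{-d}}{\Theta(R)}+\frac1{s^2}.
\end{equation}
\end{lemma}

\begin{proof}
Applying $\ell$ to \eqref{geq} gives $\beta-\mu=\ell A_\mu g=O(|\mu|/s)$, hence the first bound in \eqref{mod}. The other two follow by testing \eqref{Veq} against $\Phi_1,\Phi_2,\psi_\pm$.

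The first two bounds in \eqref{betaR} follow from \eqref{g2} and \eqref{rel}. These also give $[g](R)\lesssim\Theta(R)/s$. Thus \eqref{geq} implies $|\pa_sg(s,R)|\lesssim\e R^{-d}+s^{-2}\Theta(R)$, which is the last bound.
\end{proof}

\subsection{The $\dot H^3$ bound}

Let $\phi_R=\chi_R-\chi_{R/2}$, so that $\sum_{R>M}\phi_R=1-\chi_M$. We subtract the second correction from $\xi$, evaluating it on each shell at the parameter of that shell:
\begin{equation}\label{defS}
S=\chi_M\Sigma(\beta)+\chi_B\sum_{R>M}\phi_R\,\Sigma(\beta_R),\qquad\eta=\xi-S.
\end{equation}
Only the scales $R\le4B$ contribute, and $\eta\in\XX$. By \eqref{Sbd}, \eqref{Om} and \eqref{shell},
\begin{equation}\label{Ssmall}
\|S\|+\|y\pa_yS\|\lesssim s^{-2}\Omega=o(\e).
\end{equation}
Together with \eqref{B2}--\eqref{B4}, this gives
\begin{equation}\label{etapsi}
\|\eta\|\le2\e,\qquad(\eta,\psi_\pm)=o(\e).
\end{equation}

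\begin{proposition}[Monotonicity formula]\label{mono}
There is a $\mathcal C^1$ function $\mathcal E(s)=(H\eta,\eta)+o(\e^2)$ such that
\begin{equation}\label{monoeq}
\dds\big\{s^{4/d}\mathcal E\big\}\le\Big(\frac C{\sqrt{\log M}}+o(1)\Big)s^{4/d-1}\e^2.
\end{equation}
\end{proposition}

\noindent{\bf Proof of Proposition \ref{mono}}

\medskip\noindent{\bf step 1} The equation for $\eta$. Insert $V=Z_\beta+S+\eta$ in \eqref{Veq} and use \eqref{Seq}. We get
\begin{equation}\label{etaeq}
\pa_s\eta+\tilde A_\mu\eta=\LL\eta-Z_{\pa_s\beta+q(\beta)}+F,
\end{equation}
where, with $P_2=P-f''(W)(g,\cdot)$,
\begin{equation}\label{F}
\begin{aligned}
F={}&\tilde A_{\beta-\mu}Z_\beta-\tilde A_\mu S-\pa_sS+\LL(S-\Sigma(\beta))\\
&+iP_2V+if''(W)(g-T_\beta,Z_\beta)+if''(W)(g,\xi).
\end{aligned}
\end{equation}
Call a function \emph{negligible} if its $\dot H^1$ norm is at most $(C(\log M)^{-1/2}+o(1))\e/s$. In steps 2 to 4 we prove that
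\begin{equation}\label{Fdec}
F=\frac1s\,(K\eta+im\eta)+\text{negligible},\qquad m=\chi_Mf''(W)(T_1,\cdot),
\end{equation}
where $K:\XX\to\dot H^1$ is a compact operator which depends only on $M$. The first two terms of \eqref{F} are negligible by \eqref{mod} and \eqref{Ssmall}.

\medskip\noindent{\bf step 2} The profile terms. We have
$$S-\Sigma(\beta)=-(1-\chi_B)\Sigma(\beta)+\chi_B\sum_{R>M}\phi_R\big(\Sigma(\beta_R)-\Sigma(\beta)\big).$$
Since $\Sigma$ is quadratic, \eqref{Sbd}, \eqref{shell} and \eqref{betaR} give
$$\|\LL(S-\Sigma(\beta))\|\lesssim\frac\Omega{s^3}+\frac1s\Big(\sum_{M<R\le4B}R^{2d-4}\omega(R)^2\,\frac{\e^2R^{4-2d}}{\Theta(R)^2}\Big)^{1/2}.$$
This term is negligible by \eqref{Om} and \eqref{sumM}.

In $\pa_sS$, the terms where the derivative falls on $\chi_B$ or on $\varrho$ have norm $O(s^{-3}\Omega)$. The terms where it falls on the $\beta_R$ have total norm
$$\lesssim\frac1s\Big(\sum_{M<R\le4B}R^{2d}\omega(R)^2\Big(\frac{\e R^{-d}}{\Theta(R)}+\frac1{s^2}\Big)^2\Big)^{1/2}\lesssim\frac\e{s\sqrt{\log M}}+\frac\Omega{s^3}.$$
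All of these are negligible. The remaining term is $\chi_MD\Sigma(\beta)\,\pa_s\beta$, where $D$ is the differential in $\gamma$. By \eqref{mod} and \eqref{Ssmall}, $\pa_s\beta=\ell\LL\eta+o(\e)$. Let $\Sigma_0$ be the profile $\Sigma$ with $\varrho$ replaced by $0$. Since $s\beta=1+o(1)$ and $\varrho=o(1)$, we conclude that
$$-\pa_sS=\frac1sK_1\eta+\text{negligible},\qquad K_1\eta=-\chi_MD\Sigma_0(1)\,\ell\LL\eta.$$
The operator $K_1$ has rank at most two.

\medskip\noindent{\bf step 3} The term $P_2V$. By homogeneity, $P_2=W^{p-1}F_0(g/W)$, where $F_0(z)=f'(1+z)-f'(1)-f''(1)(z,\cdot)$. Since $2<p\le3$, we have $|F_0(z)|\lesssim|z|^{p-1}$ and $|F_0'(z)|\lesssim|z|^{p-2}$. Hence
\begin{equation}\label{P2}
|P_2|\lesssim|g|^{p-1},\qquad|\pa_yP_2|\lesssim|g|^{p-2}|\pa_yg|+\y^{-1}|g|^{p-1}.
\end{equation}
By the inequalities of H\"older, Sobolev and Hardy, and by \eqref{g4},
\begin{equation}\label{mult}
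\|P_2h\|\lesssim\big(\|g\|_{L^\infty}+\|\nabla g\|_{L^N}\big)^{2/d}\|h\|=o(1/s)\|h\|.
\end{equation}
So $P_2\xi$ is negligible.

We split $Z_\beta$ at $\rho=s^{3/5}$. As $\|(1-\chi_\rho)Z_\beta\|\lesssim s^{-1}\rho^{-d}=o(\e)$, the outer part is covered by \eqref{mult}. For $y\le2\rho$, \eqref{g1} gives $[g]\lesssim s^{-1}\y^{1/3}$, so that
$$[P_2\chi_\rho Z_\beta]\lesssim s^{-p}\y^{(p-1)/3-2d}.$$
Since $(p-1)/3<d$, this implies $\|P_2\chi_\rho Z_\beta\|\lesssim s^{-p}=o(\e/s)$.

\medskip\noindent{\bf step 4} The terms containing $f''(W)$. Put $K_2h=if''(W)(\GG h,Z_1)$. By Lemma \ref{inv}, $[K_2h]\lesssim\y^{-2-d}\|h\|$. If $h_n\rightharpoonup0$ in $\XX$, then $h_n\to0$ pointwise for $y>0$, and $|h_n|\lesssim y^{-d}$. Dominated convergence gives first $[\GG h_n]\to0$ pointwise, and then $\|K_2h_n\|\to0$. So $K_2$ is compact. By \eqref{g3}, \eqref{B1} and \eqref{Ssmall},
$$if''(W)(g-T_\beta,Z_\beta)=\frac1sK_2\eta+\text{negligible}.$$

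For the last term of \eqref{F}, use \eqref{g2} when $y\le B$, and \eqref{g1}, \eqref{Tas} when $y\ge B$. This gives
$$\y^{2d-4}[g-T_\beta]\lesssim\e+s^{-1}B^{\sigma-1}=o(1/s).$$
Also $\y^{2d-4}[T_\gamma]\lesssim|\gamma|\y^{-1}$. It follows from \eqref{hardy} that $if''(W)(g,\xi)-\frac ism\eta$ is negligible. This proves \eqref{Fdec} with $K=K_1+K_2$.

\medskip\noindent{\bf step 5} Energy identity. From \eqref{etaeq} and $HZ_\gamma=0$,
\begin{equation}\label{enid}
\dds(H\eta,\eta)=-\frac4d\,\Re\mu\,(H\eta,\eta)-\big(f''(W)(Z_\mu,\eta),\eta\big)+2(HF,\eta).
\end{equation}
Here $(H\cdot,\cdot)$ is understood as a bounded form on $\dot H^1$.

The identity is valid at our level of regularity. Indeed $e^{i\theta}\l^{-d-2}\eta(s,x/\l)$ solves the free Schr\"odinger equation with a source which is continuous in time with values in $\dot H^1$. Duhamel's formula then gives the derivative of $\|\eta\|^2$. The potential term can be differentiated because $\y^{-2}\eta\in\mathcal C(H^1)\cap\mathcal C^1(H^{-1})$. One then uses $2(f'(W)\eta,A_\mu\eta)=-(f''(W)(Z_\mu,\eta),\eta)$, which expresses the invariance of $(f'(W)\eta,\eta)$ when the same symmetry acts on $W$ and $\eta$.

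The quadratic form
$$\mathfrak q(h)=2(HKh,h)-\big(f''(W)(Z_1,h),h\big)$$
is compact on $\XX$, because $K$ is compact and the potential is $O(\y^{-4})$. By \eqref{Fdec} and \eqref{enid},
\begin{equation}\label{en2}
s\dds(H\eta,\eta)+\frac4d(H\eta,\eta)\le\mathfrak q(\eta)+2(im\eta,H\eta)+\Big(\frac C{\sqrt{\log M}}+o(1)\Big)\e^2.
\end{equation}

\medskip\noindent{\bf step 6} Removal of the localized quadratic terms. The following lemma is proved in Appendix \ref{appC}.

\begin{lemma}[Averaging]\label{aver}
Let $\mathfrak q$ be a compact quadratic form on $\XX$. Let $m$ be a smooth, radial, compactly supported field of symmetric linear maps of $\CC$, and let $\delta>0$. There are a bounded quadratic form $\mathfrak m$ on $\XX$ and a constant $C_*$ with the following property. If $\eta\in\mathcal C(I,\XX)$ solves $\pa_s\eta=\Pi\LL\eta+h$ on an interval $I$, with $\y^{-1}h\in\mathcal C(I,L^2)$, then
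$$\Big|\dds\mathfrak m(\eta)-\mathfrak q(\eta)-2(im\eta,H\eta)\Big|\le\delta\|\eta\|^2+C_*\Big(\sum_\pm(\eta,\psi_\pm)^2+\|\eta\|\,\|\y^{-1}h\|_{L^2}\Big).$$
\end{lemma}

Our $m$ is symmetric, since $f$ is a gradient. Applying $\Pi$ to \eqref{etaeq}, we see that the lemma applies with $h=\Pi(F-\tilde A_\mu\eta)$, and that $\|\y^{-1}h\|_{L^2}\lesssim_M\e/s$. Take $\delta=1/M$ and
$$\mathcal E=(H\eta,\eta)-\frac1s\,\mathfrak m(\eta).$$
Both $\mathfrak m$ and $C_*$ depend only on $M$. Hence $\mathfrak m(\eta)/s=o(\e^2)$, and by \eqref{etapsi} the terms containing $C_*$ are $o(\e^2)$. Now \eqref{monoeq} follows from \eqref{en2}.\qed

\subsection{Improvement of the norms}

\begin{lemma}\label{impnorm}
If $M$ and then $s_0$ are large enough, then $\|\xi\|\le\e/2$ and $\|g\|+\|g\|_{L^\infty}\le\delta_0/2$. Moreover $v=u-e^{i\theta}\l^{-d}W(\cdot/\l)$ satisfies
\begin{equation}\label{vs}
\|\pa_sv\|\lesssim\e.
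\end{equation}
\end{lemma}

\begin{proof}
By \eqref{scales}, $\dds(s^{4/d}\e^2)\ge\frac1{15}s^{4/d-1}\e^2$. By Lemma \ref{init} and \eqref{Ssmall}, $\mathcal E(s_0)=o(\e(s_0)^2)$. We integrate \eqref{monoeq} and use \eqref{coer} and \eqref{etapsi}:
$$\|\eta\|^2\le\big(C(\log M)^{-1/2}+o(1)\big)\e^2.$$
We now fix $M$ so that $C(\log M)^{-1/2}\le1/16$. Then \eqref{Ssmall} gives $\|\xi\|\le\e/2$.

Next, $v=e^{i\theta}\l^{-d}g(s,\cdot/\l)$. By \eqref{geq} and \eqref{mod}, $\|\pa_sv\|=\|\xi+Z_{\beta-\mu}\|\lesssim\e$. Therefore $\|g(s)\|=\|v(s)\|\le\|g_0\|+Cs_0^{-3/10}=o(\delta_0)$. The $L^\infty$ bound follows from \eqref{g4}.
\end{proof}

\subsection{Dynamics of the exponential modes}

\begin{lemma}\label{modes}
There holds $|a_-|\le\frac12s^{-7/4}$, and $\zeta_2\pa_s\zeta_2>0$ whenever $|\zeta_2|\ge\frac12$.
\end{lemma}

\begin{proof}
By \eqref{mod}, \eqref{B3} and \eqref{B4}, $\pa_s(s^{7/4}a_\pm)=\pm\nu s^{7/4}a_\pm+o(1)$. Both claims follow, since $s_0^{7/4}a_-(s_0)=o(1)$.
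\end{proof}

\subsection{The sharp law for $\beta$}

\begin{lemma}\label{sharp}
Write $s\tilde\beta=1+z_1+iz_2$. Then
\begin{gather}
|\tilde\beta-\beta|\lesssim s^{-1}(\log s)^{-3/2},\qquad|s\beta-1|\lesssim(\log s)^{-1},\label{s1}\\
\pa_s(sz_1)=-\varrho+O\big((\log s)^{-3/2}\big).\label{s2}
\end{gather}
Moreover $\zeta_1\pa_s\zeta_1>0$ whenever $|\zeta_1|\ge\frac12$.
\end{lemma}

\begin{proof}
Put $\vartheta=(\log s)^{-3/2}$ and $G(s)=g(s,B)$. By \eqref{g2}, \eqref{Tas} and \eqref{rel},
$$G=i\bar\beta\,\Theta(B)\big(1+O(\vartheta)\big),\qquad B\pa_yg(s,B)=\big(\varrho+O(\vartheta)\big)G.$$
The first identity is the first bound in \eqref{s1}.

We evaluate \eqref{geq} at $y=B=\sqrt s$. Its right hand side is $O(\e B^{-d})=O(\vartheta|G|/s)$. Hence
$$\frac{G_s}G=-\mu+\Big(\frac1{2s}-\frac{\Re\mu}d\Big)\frac{B\pa_yg(s,B)}G+O\Big(\frac\vartheta s\Big)=-\tilde\beta-\frac\varrho{2s}+O\Big(\frac\vartheta s\Big).$$
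In the last step we used \eqref{B1}, \eqref{mod}, and the fact that $d=1$ when $\varrho\ne0$. Since $\pa_s\log\Theta(B)=\varrho/(2s)+O(\vartheta/s)$, we obtain
$$\pa_s\tilde\beta=-|\tilde\beta|^2-\frac\varrho s\,\tilde\beta+O\Big(\frac\vartheta{s^2}\Big).$$
By \eqref{B1}, $|z_1|+|z_2|\lesssim(\log s)^{-1/2}$. The equation therefore becomes
$$\pa_s(sz_1)=-z_1^2-z_2^2-\varrho+O(\vartheta),\qquad s\,\pa_sz_2=z_2+O(\vartheta).$$
The first right hand side is $O(1/\log s)$, and $|z_1(s_0)|\lesssim s_0^{-1/2}$. So $|z_1|\lesssim1/\log s$. With \eqref{B4}, this gives the second bound in \eqref{s1}, and then \eqref{s2}. The second equation gives $s\,\pa_s\zeta_1=\zeta_1+o(1)$.
\end{proof}

\section{Description of the singularity}

\noindent{\bf Proof of Proposition \ref{key}}

\medskip
Suppose that $s^*(\alpha)<\infty$ for every $\alpha\in[-1,1]^2$. On $[s_0,s^*)$, $\l$ is bounded above and below, by \eqref{mod}. The norms $\|u\|_{H^1}$, $\|u\|_{L^\infty}$ and $\|\pa_tu\|$ are then bounded, by conservation of mass, \eqref{B1} and \eqref{B2}. By \eqref{nls}, so is $\|u\|_{H^3}$. The solution and its decomposition therefore extend past $s^*$.

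By Lemmas \ref{impnorm}, \ref{modes} and \ref{sharp}, the inequalities \eqref{B1}--\eqref{B3} are strict on $[s_0,s^*]$. Hence $\max_j|\zeta_j(s^*)|=2$. By the same lemmas, $|\zeta_j|$ has a positive derivative as soon as $|\zeta_j|\ge\frac12$. So $s^*$ is the first time at which $(\zeta_1,\zeta_2)$ meets the boundary of $[-2,2]^2$, and the exit is transverse. By continuous dependence on the data, the map
$$\Psi:[-1,1]^2\to\RR^2\setminus\{0\},\qquad\Psi(\alpha)=(\zeta_1,\zeta_2)(s^*(\alpha))$$
is continuous.

If $\alpha_j=\pm1$, then $\pm\zeta_j(s_0)>\frac12$ by Lemma \ref{init}, and so $\pm\Psi_j(\alpha)>0$. By the Poincar\'e--Miranda form of Brouwer's theorem, $\Psi$ has a zero. This is a contradiction.\qed

\medskip\noindent{\bf Proof of Theorem \ref{main}}

\medskip
Choose $h_0$ so that $u_0\in\mathcal C_c^\infty$, and take $\alpha$ from Proposition \ref{key}. The two bounds involving $\alpha^*$ follow from \eqref{B2} once $\delta_0<\alpha^*$. From now on $s_0$ is fixed and $s\to\infty$.

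\medskip\noindent{\bf step 1} The blow up speed. Integrating \eqref{s2} gives $z_1=-\varrho+O((\log s)^{-3/2})$. By \eqref{mod}, \eqref{s1} and \eqref{B4},
$$-d\,\frac{\l_s}\l=\frac{1-\varrho}s+O\Big(\frac1{s(\log s)^{3/2}}\Big),\qquad|\theta_s|\lesssim\frac1{s(\log s)^{5/4}}.$$
Both error terms are integrable. So $\theta$ has a limit $\theta^*$, and for some $c>0$,
$$\l\sim c\,\frac{(\log s)^2}s\quad(N=4),\qquad\l\sim c\,s^{-2/3}\quad(N=5).$$
Thus $T=\int_{s_0}^\infty\l^2\,ds$ is finite, and
$$T-t\sim c^2\,\frac{(\log s)^4}s\quad(N=4),\qquad T-t\sim3c^2s^{-1/3}\quad(N=5).$$
This gives the stated laws for $\l$, with $\kappa=1/c$ if $N=4$ and $\kappa=1/(9c^3)$ if $N=5$.

\medskip\noindent{\bf step 2} The limiting profile. By \eqref{vs}, $v$ converges in $\dot H^1$ to some $u^*$, and $\|v(s)-u^*\|\lesssim s\e(s)$. This proves \eqref{conv}. In particular $u(t)$ converges to $u^*$ weakly in $\dot H^1$, but not strongly. So $T$ is the maximal time of existence. Conservation of mass gives $u^*\in L^2$.

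Finally, let $r=\l(s)\sqrt s$. This radius is continuous in $s$ and tends to $0$. By \eqref{hardy}, \eqref{coord} and \eqref{rel},
$$u^*(r)=\frac{e^{i\theta}}{\l^d}\Big(g(s,B)+O(s\e B^{-d})\Big)\sim ie^{i\theta^*}\frac{\Theta(B)}{s\l^d}.$$
If $N=4$, the last quotient is equivalent to $2/(c\log s)$, hence to $\kappa/|\log r|$. If $N=5$, it tends to $\frac{5\pi}8c^{-3/2}=\frac{15\pi}8\sqrt\kappa$. This completes the proof of \eqref{law4} and \eqref{law5}.\qed

\appendix

\section{Local theory and initial bounds}\label{appA}

\subsection{Solutions in $H^3$}

We recall Kato's argument \cite{Ka}. Fix $\frac52<\varsigma<3$. Since $f\in\mathcal C^2$ and $H^\varsigma\subset L^\infty\cap W^{1,N}$, the map $u\mapsto f'(u)$ sends $H^\varsigma$ to the bounded operators on $H^1$. It is continuous, and bounded on bounded sets.

Consider the functions $u$ with $u(0)=u_0$ and $\|u\|_{L^\infty H^3}+\|\pa_tu\|_{L^\infty H^1}\le C$ on a short time interval. The Duhamel map $u\mapsto\tilde u$ preserves this set for a suitable $C$: one estimates $\pa_t\tilde u$ from the differentiated equation, and then $\Delta\tilde u=-i\pa_t\tilde u-f(u)$. The map is a contraction for the $L^\infty L^2$ distance. The time of existence depends only on $\|u_0\|_{H^3}$.

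By interpolation, $u$ is continuous in $H^\varsigma$ with respect to time and to the data. The linear equation $\pa_t^2u=i(\Delta+f'(u))\pa_tu$ then gives the same continuity for $\pa_tu$ in $H^1$, and hence for $u$ in $H^3$.

\subsection{Proof of Lemma \ref{init}}

We have $\ell g_0=0$. By \eqref{Tas} and \eqref{data},
$$\|g_0\|\lesssim\frac{B_1^d\log s_0}{s_0}=o(\delta_0),\qquad\|g_0\|_{L^\infty}\lesssim\frac{\log s_0}{s_0},\qquad\|\y^{-1}\pa_yg_0\|_{L^2}\lesssim\frac{B_1^{1/2}\log s_0}{s_0}.$$
Since $\pa_y\NN(g)=P\,\pa_yg+P_2\,\pa_yW$, the bound \eqref{P2} gives
$$\|\NN(g_0)\|\lesssim\|g_0\|_{L^\infty}^{p-1}+\|g_0\|_{L^\infty}\|\y^{-1}\pa_yg_0\|_{L^2}=o(\e(s_0)).$$
By \eqref{ell},
$$V(s_0)-Z_{\beta_0}=-\LL\big((1-\chi_{B_1})T_{\beta_0}\big)+\alpha_2s_0^{-7/4}\LL\Upsilon+\LL h_0+i\NN(g_0).$$
By \eqref{shell}, the first term has norm $O(s_0^{-1}B_1^{d-2}\log s_0)=o(\e(s_0))$. So the whole expression is $o(\e(s_0))$ in $\dot H^1$. This proves the bounds on $\beta$ and $\xi$.

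Testing the same identity against the Schwartz functions $\psi_\pm$ gives
$$|a_+-\alpha_2s_0^{-7/4}|+|a_-|\lesssim s_0^{-2}(\log s_0)^2.$$
Finally, $g_0=T_{\beta_0}+O(s_0^{-2})$ at $y=\sqrt{s_0}$. So \eqref{Tas} gives $\tilde\beta=\beta_0+O(s_0^{-3/2})$, and hence $\zeta_1=\alpha_1+o(1)$.\qed

\section{Absence of embedded eigenvalues}\label{appB}

\begin{lemma}\label{noeig}
Let $N\in\{4,5\}$ and $k>0$. If $\varphi_1,\varphi_2\in\dot H^1$ are real and radial, and
\begin{equation}\label{eig}
H_+\varphi_1=-k^2\varphi_2,\qquad H_-\varphi_2=-k^2\varphi_1,
\end{equation}
then $\varphi_1=\varphi_2=0$.
\end{lemma}

\begin{proof}
We use the variable $r=y/\sqrt{N(N-2)}$, and rescale $k$ and $H_\pm$ accordingly. Then
$$W=(1+r^2)^{-d},\qquad H_-=-\Delta-U,\qquad H_+=-\Delta-pU,\qquad U=\frac{N(N-2)}{(1+r^2)^2}.$$
Moreover $H_-W=0$ and $H_+(zW)=0$, where $z=\frac{1-r^2}{1+r^2}$.

Suppose that $(\varphi_1,\varphi_2)\ne0$. These functions are smooth. With $c=\frac{(N-1)(N-3)}4$, the functions $X_j=r^{(N-1)/2}\varphi_j$ solve
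$$X_1''=\Big(\frac c{r^2}-pU\Big)X_1+k^2X_2,\qquad X_2''=\Big(\frac c{r^2}-U\Big)X_2+k^2X_1.$$
At infinity this is an integrable perturbation of a system with constant coefficients. By Levinson's theorem \cite[Chapter 3]{CL}, it has a basis of solutions asymptotic, with their derivatives, to $e^{\pm kr}(1,1)$ and $e^{\pm ikr}(1,-1)$. Since $X_j'\in L^2(dr)$, we can normalize the solution so that
\begin{equation}\label{lev}
X_j\sim e^{-kr},\qquad X_j'\sim-ke^{-kr}\qquad(r\to\infty,\ j=1,2).
\end{equation}

\smallskip\noindent{\bf step 1} The case $k^2\ge15$. Write $X_1=\rho\sin\vartheta$ and $X_2=\rho\cos\vartheta$ with $\rho\ge0$. Let $(r_*,\infty)$ be the maximal interval on which $\rho>0$ and $\rho'<0$. On this interval,
\begin{align*}
\vartheta''+2\frac{\rho'}\rho\vartheta'&=k^2\cos2\vartheta-(p-1)U\sin\vartheta\cos\vartheta,\\
\frac{\rho''}\rho&=\frac c{r^2}-pU+Q+2\vartheta'^2,\qquad\text{where }\ Q=k^2\sin2\vartheta+(p-1)U\cos^2\vartheta-\vartheta'^2.
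\end{align*}
The first equation gives
$$Q'=4\frac{\rho'}\rho\vartheta'^2+(p-1)U'\cos^2\vartheta\le0.$$
By \eqref{lev}, $Q\to k^2$ at infinity. So $Q\ge15$ on $(r_*,\infty)$. For $(N,c)=(4,\frac34)$ and $(N,c)=(5,2)$ we have
$$(1+r^2)^2\Big(15+\frac c{r^2}\Big)\ge15+2c+2\sqrt{c(30+c)}\ge N(N+2).$$
Hence $\rho''\ge0$ on $(r_*,\infty)$. This forces $r_*=0$. Then $\rho$ is positive and decreasing on $(0,\infty)$, which contradicts $\rho(0)=0$.

\smallskip\noindent{\bf step 2} The case $k^2<15$: the region $r\ge1$. Put
$$I_1(r)=\int_r^\infty\varphi_1W\,t^{N-1}dt,\qquad I_2(r)=-\int_r^\infty\varphi_2\,zW\,t^{N-1}dt.$$
Taking Wronskians in \eqref{eig}, we find
\begin{equation}\label{wr}
r^{N-1}W^2\Big(\frac{\varphi_2}W\Big)'=-k^2I_1,\qquad r^{N-1}z^2W^2\Big(\frac{\varphi_1}{zW}\Big)'=k^2I_2.
\end{equation}
In particular $I_j(0)=0$, and so $I_j=O(r^N)$ near $0$.

Suppose that $\varphi_1,\varphi_2>0$ on $(r_0,\infty)$ for some $r_0>1$. Since $z<0$ there, $I_1$ and $I_2$ are positive. By \eqref{wr}, $\varphi_2/W$ and $\varphi_1/(|z|W)$ are decreasing, and so $\varphi_1(r_0),\varphi_2(r_0)>0$. Starting from \eqref{lev}, we conclude that $\varphi_1,\varphi_2>0$ on $(1,\infty)$. Hence $I_1,I_2>0$ on $[1,\infty)$.

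\smallskip\noindent{\bf step 3} The case $k^2<15$: the region $r<1$. Let $D=r^{N-1}zW^2$, which is positive on $(0,1)$. There, \eqref{wr} reads
$$-\Big(\frac{I_1'}D\Big)'=\frac{k^2I_2}{zD},\qquad-\Big(\frac{I_2'}D\Big)'=\frac{k^2zI_1}D.$$
The functions $n_j=D^{-1/2}\max(-I_j,0)$ vanish near $r=1$, and are $O(r^{(N+1)/2})$ near $r=0$. Testing the two equations against the negative parts of $I_1$ and $I_2$ gives
\begin{equation}\label{neg}
\int_0^1\big(n_1'^2+\mathcal Pn_1^2\big)\le k^2\int_0^1\frac{n_1n_2}z,\qquad\int_0^1\big(n_2'^2+\mathcal Pn_2^2\big)\le k^2\int_0^1z\,n_1n_2.
\end{equation}
Here $\mathcal P=\frac14(D'/D)^2-\frac12(D'/D)'$. Since $D'/D=(N-1)\frac zr-\frac{2r}{1-r^2}$,
$$\mathcal P=\frac{(N-1)^2z^2}{4r^2}+\frac{N-1}2\Big(\frac1{r^2}-\frac{4r^2}{(1+r^2)^2}\Big)+\frac{1+2r^2}{(1-r^2)^2}.$$
Let $t=r^2/(1-r^2)$. Then $z=1/(1+2t)$ and $\mathcal P\ge\frac3{2t}+1+4t+3t^2$. Therefore
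$$\mathcal P+9-\frac{15}{4z}\ge\frac3{2t}+\frac{25}4-\frac72t+3t^2\ge\frac3{2t}+5\ge\frac{8+2\sqrt{15}}{1+2t}>15z.$$
Add one quarter of the first inequality in \eqref{neg} to the second. Using $\int_0^1n_j'^2\ge\pi^2\int_0^1n_j^2$ and $n_1n_2\le\frac14n_1^2+n_2^2$, we get
$$\int_0^1\Big[\mathcal P+\pi^2-15\Big(z+\frac1{4z}\Big)\Big]\Big(\frac{n_1^2}4+n_2^2\Big)\le0.$$
The bracket is positive, so $n_1=n_2=0$.

\smallskip\noindent{\bf step 4} Conclusion for $k^2<15$. We now know that $I_1\ge0$ on $(0,\infty)$. By \eqref{wr}, $\varphi_2/W$ is nonincreasing, and hence $\varphi_2>0$ everywhere. Test the first equation in \eqref{eig} against $W$, and use $H_+W=-(p-1)UW$ and $I_1(0)=0$:
$$0<k^2\int_0^\infty\varphi_2W\,r^{N-1}dr=(p-1)\int_0^\infty U\varphi_1W\,r^{N-1}dr=(p-1)\int_0^\infty U'I_1\,dr\le0.$$
This contradiction ends the proof.
\end{proof}

\section{Proof of the averaging lemma}\label{appC}

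\noindent{\bf step 1} The linearized group. The operator $\LL$ is a bounded perturbation of $i\Delta$ on $\dot H^1_{rad}$, so it generates a group there. The potentials are smooth with bounded derivatives. Hence $e^{t\LL}$ and $e^{t\LL^*}$ act continuously on the Schwartz class. The group $e^{t\LL}$ fixes each $Z_\gamma$. It preserves $(H\cdot,\cdot)$ on Schwartz functions, and so on $\dot H^1_{rad}$ by density. By \eqref{coer}, this form is a Hilbert scalar product on
$$\XX_c=\{\eta\in\XX:\ (\eta,\psi_\pm)=0\},$$
and $\mathcal U(t)=\Pi e^{t\LL}$ is an orthogonal group on $\XX_c$.

We claim that its complexified generator has no eigenvalue. If $\eta\in\XX_c$ is in its kernel, then $\LL\eta=Z_\gamma$ for some $\gamma$. So $\eta$ is smooth and equals $T_\gamma$. By \eqref{Tas} and \eqref{hardy}, $\gamma=0$, and hence $\eta=0$.

An eigenvalue $\pm ik^2\ne0$ gives $\eta_1,\eta_2\in\XX_c$, not both zero, such that $\LL\eta_1=-k^2\eta_2$ and $\LL\eta_2=k^2\eta_1$ modulo the $Z_\gamma$. After adding suitable $Z_\gamma$ to $\eta_1$ and $\eta_2$, these equations hold exactly. Then $(\Re\eta_2,\Im\eta_1)$ and $(\Re\eta_1,-\Im\eta_2)$ both solve \eqref{eig}. This contradicts Lemma \ref{noeig}.

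\medskip\noindent{\bf step 2} Reduction to rank one. Since $m$ is symmetric and compactly supported,
$$\dds(m\eta,\eta)=2(im\eta,H\eta)-2(m\eta,Z_{\ell\LL\eta})+2(m\eta,h).$$
The middle term is a form of finite rank. We include $(m\eta,\eta)$ in $\mathfrak m$ and change $\mathfrak q$ accordingly. This reduces the proof to the case $m=0$.

Let $\mathcal D$ be the space of radial Schwartz functions $\varphi$ such that $(Z_\gamma,\varphi)=0$ for all $\gamma$. An element of $\XX$ annihilated by $\mathcal D$ is one of the $Z_\gamma$, and so it is zero. Hence $\mathcal D$ is dense in the dual of $\XX$. By the spectral theorem, $\mathfrak q$ is a norm limit of finite sums of forms $\pm(\cdot,\varphi)^2$ with $\varphi\in\mathcal D$. It therefore suffices to treat $\mathfrak q=(\cdot,\varphi)^2$.

\medskip\noindent{\bf step 3} Averaging in time. Let $\varphi_t=e^{t\LL^*}\varphi\in\mathcal D$. For $\tau>0$, put
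$$\mathfrak m(\eta)=-\int_0^\tau\Big(1-\frac t\tau\Big)(\eta,\varphi_t)^2\,dt,\qquad\mathfrak q_\tau(\eta)=\frac1\tau\int_0^\tau(\eta,\varphi_t)^2\,dt.$$
We have $\pa_s(\eta,\varphi_t)=\pa_t(\eta,\varphi_t)+(h,\varphi_t)$. An integration by parts in $t$ gives
$$\dds\mathfrak m(\eta)=(\eta,\varphi)^2-\mathfrak q_\tau(\eta)+O_\tau\big(\|\eta\|\,\|\y^{-1}h\|_{L^2}\big).$$

Let $\varphi^\sharp\in\XX_c$ satisfy $(\eta,\varphi)=(H\eta,\varphi^\sharp)$ on $\XX_c$. Then $(\eta,\varphi_t)=(H\eta,\mathcal U(-t)\varphi^\sharp)$ on $\XX_c$. The square of the Hilbert--Schmidt norm of $\mathfrak q_\tau$ on $\XX_c$ is therefore
$$\frac1{\tau^2}\int_0^\tau\!\!\int_0^\tau\big(H\varphi^\sharp,\mathcal U(t-t')\varphi^\sharp\big)^2\,dt\,dt'.$$
By step 1, the spectral measure of $\varphi^\sharp$ has no atom. By Wiener's theorem \cite{RS}, this quantity tends to $0$ as $\tau\to\infty$.

Finally, every $\eta\in\XX$ differs from an element of $\XX_c$ by a vector of norm $O(\sum_\pm|(\eta,\psi_\pm)|)$. For $\tau$ large we thus obtain
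$$0\le\mathfrak q_\tau(\eta)\le\delta\|\eta\|^2+C_\tau\sum_\pm(\eta,\psi_\pm)^2.$$
This proves Lemma \ref{aver}.\qed

\end{document}
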